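\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\vp}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\clo}{cl}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{prb}{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{stp}{Step}
\numberwithin{equation}{section}

\begin{document}

\title{Remarks on the decomposition of Sidon sets\\
and on the constants in the Khintchine inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for any $\vp>0$, every Sidon set of non-zero integers is a finite
union of sets with Sidon constant at most $1+\vp$. On each piece the characters are
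$(1+\vp)$-equivalent to independent Steinhaus variables in every vector valued
$L_p$-space, so they satisfy the non-commutative Khintchine inequalities with almost
the best constants. Previously one could only extract a proportional subset of this
kind. The same method shows that a Sidon set with $n$ elements in any Abelian group
is a union of $O(\log\log n)$ quasi-independent sets and, if the group is torsion
free, of $O(\log\log n)$ $\vp$-Kronecker sets. The known bound was $O(\log n)$ in
both cases. Whether a bounded number of such sets suffices remains open. The proofs
combine a correlation inequality for plane rotators with Sperner's lemma.
\end{abstract}

2020 MSC 43A46, 42A55, 46L52, 05C15
\bigskip

The Khintchine inequalities, commutative or not, are first proved for independent
variables and then carried over to lacunary sequences of characters. For instance,
the extrapolation argument of \cite{P3} gives the non-commutative inequality in $L_1$
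for a large class of such sequences, with a constant depending on the sequence.
Behind results of this type lies an old question: how far is a lacunary sequence
from being independent? For Sidon sets, the classical lacunary sets, one hopes that
the two notions differ only by the operation of taking finite unions. We prove here
a metric form of this statement, and we come closer to its arithmetic form.

Let $\Gamma$ be a discrete Abelian group and $G$ its dual, with normalized Haar
measure $dx$. Let $\bb T=\bb R/\bb Z$, and for $t\in\bb T$ let $\|t\|$ be the
distance to $0$. We write $\gamma x\in\bb T$ for the pairing of $\gamma\in\Gamma$
with $x\in G$, and we set $e_\gamma(x)=\exp(2\pi i\gamma x)$. The letters $C,c$
denote positive numerical constants. A set $\Lambda\subset\Gamma$ is Sidon with
constant at most $S$ if
\[
\sum|a_\gamma|\le S\Big\|\sum a_\gamma e_\gamma\Big\|_\infty
\]
for all finitely supported scalars $(a_\gamma)_{\gamma\in\Lambda}$. We always assume
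$0\notin\Lambda$. By Rudin's theorem (\cite[5.7.7]{Ru}), such a set satisfies the
Khintchine inequalities $\|\sum a_\gamma e_\gamma\|_p\le S\sqrt p\,
(\sum|a_\gamma|^2)^{1/2}$ for $p\ge2$. We use them in the standard equivalent form
\begin{equation}\label{sg}
\int\exp\Big(\re\sum_{\gamma\in\Lambda}a_\gamma e_\gamma\Big)dx\le
\exp\Big(\frac{\sigma^2}2\sum|a_\gamma|^2\Big),\qquad\sigma=CS.
\end{equation}

A \emph{relation} in a finite set $A\subset\Gamma$ is a vector $R\in\{0,\pm1\}^A$
with $\sum R_\gamma\gamma=0$. Its length $|R|$ is the number of its non-zero
entries. A set is \emph{quasi-independent} if it has no non-zero relation. Pisier
\cite{P2} (see also \cite{B2}) proved that $\Lambda$ is Sidon iff there is
$\delta>0$ such that every finite $A\subset\Lambda$ has a quasi-independent subset of
size at least $\delta|A|$, with each of $S$ and $1/\delta$ bounded in terms of the
other. He asked whether every Sidon set is a finite union of quasi-independent sets.
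This is true in groups of bounded exponent (\cite{MM,B1,Le}). In general, Bourgain
\cite{B1} obtained a finite decomposition into sets without relations of length at
most a given $\ell$.

When $\Gamma$ is torsion free, there are two more theorems of the proportional kind.
Graham and Hare (see \cite{GH}) extract proportional $\vp$-Kronecker subsets (the
definition is in \S\ref{s2}), and Hare and Yang \cite{HY} extract proportional
subsets with Sidon constant at most $1+\vp$.

Applied repeatedly, each of these three extraction theorems partitions a Sidon set
with $n$ elements into $O(\log n)$ good sets. As far as we know, no better bound was
available in any of the three cases, even for $\Gamma=\bb Z$. The logarithm cannot
be removed by a general principle: for the closely related $B_h$ property,
proportional subsets do not give a finite decomposition \cite{NRS}.

Our main result, in \S\ref{s1}, removes the logarithm from the third statement:
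\emph{a Sidon set in a torsion free group is a finite union of sets with Sidon
constant at most $1+\vp$.} In \S\ref{s2} and \S\ref{s3} we replace $\log n$ by
$\log\log n$ in the other two. We also show that, in any Abelian group, a Sidon set
is a union of $O(S^2)$ sets whose Sidon constants are bounded by a numerical
constant. We do not obtain a bounded number of quasi-independent or Kronecker
pieces, so Pisier's problem itself is not settled here. In \S\ref{s4} we give a
version for bounded subgaussian sequences, with no group structure.

The idea is to replace the span of a finite set $T\subset\Lambda$ by a ``soft span''.
We observe $(\gamma x)_{\gamma\in T}$ with a little noise, and we collect the
elements of $\Lambda$ about which this observation says something. By \eqref{sg}
there are only $O(|T|)$ of them, and their set increases with $T$. For a linear span
one would now invoke the Rado--Horn theorem. The soft span has no exchange property,
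but the topological method of Aharoni and Haxell \cite{AH} does not need one.

\section{Pieces with Sidon constant close to $1$}\label{s1}

\begin{thm}\label{main}
Let $\Gamma$ be torsion free, let $\Lambda\subset\Gamma\setminus\{0\}$ be a Sidon
set with constant at most $S$, and let $0<\vp<1$. Then $\Lambda$ can be partitioned
into at most $CS^2\vp^{-1}\log(2/\vp)$ sets, each with Sidon constant at most
$1+\vp$.
\end{thm}

We first describe the noise. For $J\ge2$, let $w=w_J$ be the probability density on
$\bb T$ proportional to $\exp(J\cos2\pi t)$. It is even, and its Fourier
coefficients are non-negative. Since
$8\|t\|^2\le1-\cos2\pi t\le2\pi^2\|t\|^2$, we have
\begin{equation}\label{w}
w(t)\le C\sqrt J\,e^{-8J\|t\|^2},\qquad\int\|t\|^2w(t)\,dt\le C/J,\qquad
\hat w(1)\ge1-C/J.
\end{equation}
For a finite set $T\subset\Gamma$ and $\psi\in\bb T^T$, put
\[
W_{T,\psi}(x)=\prod_{\gamma\in T}w(\psi_\gamma-\gamma x),
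\]
and let $\mu_{T,\psi}$ be the probability on $G$ with density proportional to
$W_{T,\psi}$. Suppose that $x$ is uniform on $G$ and that
$\psi_\gamma=\gamma x+N_\gamma$, where the $N_\gamma$ are independent of $x$ and of
each other, with density $w$. Then $\mu_{T,\psi}$ is the conditional law of $x$ given
$\psi$. For $\chi\in\Gamma$ we define
\[
\rho(\chi|T)=\int e_\chi\,d\mu_{T,0},\qquad
\Delta(\chi|T)=\sum_{k\ge1}k^{-2}\rho(k\chi|T)^2.
\]
The number $\rho(\chi|T)$ is real, because $\mu_{T,0}$ is symmetric.

The argument has four steps. Only the last assertion of Step \ref{st2} requires
$\Gamma$ to be torsion free.

\begin{stp}\label{st1}
For all $T,\psi,\chi$ we have
\begin{equation}\label{dom}
\Big|\int e_\chi\,d\mu_{T,\psi}\Big|\le\rho(\chi|T).
\end{equation}
Moreover $0\le\rho(\chi|T')\le\rho(\chi|T)$ whenever $T'\subset T$.
\end{stp}

\begin{stp}\label{st2}
If $\Lambda$ satisfies \eqref{sg}, then for every finite $T$
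\begin{equation}\label{few}
\sum_{\gamma\in\Lambda}\rho(\gamma|T)^2\le C\sigma^2|T|\log J.
\end{equation}
If $\Gamma$ is torsion free, the same bound holds for
$\sum_{\gamma\in\Lambda}\Delta(\gamma|T)$.
\end{stp}

\begin{stp}\label{st3}
Let $V$ be a finite set and $L\ge1$. Suppose that to each $T\subset V$ is attached a
set $\clo(T)\subset V$, increasing with $T$, such that $|\clo(T)|\le L|T|$. Then $V$
can be partitioned into at most $\lceil2L\rceil$ classes, each of which has an
enumeration $v_1,\dots,v_m$ with $v_i\notin\clo(\{v_1,\dots,v_{i-1}\})$ for all $i$.
\end{stp}

\begin{stp}\label{st4}
Let $\gamma_1,\dots,\gamma_m$ be distinct, with
$\Delta(\gamma_i|\{\gamma_1,\dots,\gamma_{i-1}\})\le\delta$ for all $i$. Let
$\psi_i=\gamma_ix+N_i$ as above. Then there are independent variables
$U_1,\dots,U_m$, uniform on $\bb T$, such that for all $i$
\begin{equation}\label{cpl}
\bb E\|U_i-\psi_i\|^2\le\delta\qquad\text{and}\qquad
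\|U_i-\psi_i\|\le\delta^{1/3}\quad\text{almost surely}.
\end{equation}
\end{stp}

Step \ref{st3} is purely combinatorial and is proved in \S\ref{app}.

\begin{proof}[Proof of Step \ref{st1}]
For the plane rotator model, \eqref{dom} is due to Messager, Miracle-Sol\'e and
Pfister \cite{MMP}. We give the proof, by Ginibre's method \cite{Gi}, for an
arbitrary $G$. It suffices to show that
$\rho(\chi|T)-\int\cos2\pi(\chi x-\alpha)\,d\mu_{T,\psi}(x)\ge0$ for every
$\alpha\in\bb T$. Up to a positive factor, this difference equals
\[
\iint\big[\cos2\pi\chi x-\cos2\pi(\chi x'-\alpha)\big]
\exp\Big(J\sum_{\gamma\in T}\big[\cos2\pi\gamma x+
\cos2\pi(\gamma x'-\psi_\gamma)\big]\Big)dx\,dx'.
\]
If $u,u',z$ are independent and uniform on $G$, then $(x,x')=(u-u',u+u'+z)$ is
uniform on $G^2$. Fix $z$, and choose $b,b_\gamma\in\bb T$ with $2b=\alpha-\chi z$
and $2b_\gamma=\psi_\gamma-\gamma z$. The brackets become respectively
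\[
2\sin2\pi(\chi u-b)\,\sin2\pi(\chi u'-b)\quad\text{and}\quad
2\cos2\pi(\gamma u-b_\gamma)\,\cos2\pi(\gamma u'-b_\gamma).
\]
Expanding the exponential, we find that the integrand is a uniformly convergent sum
of terms $\varphi(u)\varphi(u')$ with $\varphi$ real. Its integral in $(u,u')$ is
thus a sum of squares. This proves \eqref{dom}, and in particular $\rho\ge0$.

Now let $T'\subset T$. Since $\int w=1$, the function $W_{T',0}$ is the integral of
$W_{T,\psi}$ over those $\psi$ that vanish on $T'$. Hence $\mu_{T',0}$ is an average
of measures $\mu_{T,\psi}$, and \eqref{dom} gives $\rho(\chi|T')\le\rho(\chi|T)$.
\end{proof}

\begin{proof}[Proof of Step \ref{st2}]
We may assume $\Lambda$ finite. We use the following form of Chang's lemma
\cite{Ch}: for every bounded probability density $F$ on $G$,
\begin{equation}\label{chang}
\sum_{\gamma\in\Lambda}\Big|\int e_\gamma F\,dx\Big|^2\le2\sigma^2\log\|F\|_\infty.
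\end{equation}
To check it, call $\Sigma$ the left side and let $f=\re\sum a_\gamma e_\gamma$ with
$\bar a_\gamma=\sigma^{-2}\int e_\gamma F$. By Jensen's inequality and \eqref{sg},
\[
e^{\Sigma/\sigma^2}=\exp\int fF\le\int e^fF\le\|F\|_\infty\,e^{\Sigma/2\sigma^2}.
\]

Since $\hat w\ge0$ and $\hat w(0)=1$, we have $\int W_{T,0}\,dx\ge1$. By \eqref{w},
the density of $\mu_{T,0}$ is therefore at most $(C\sqrt J)^{|T|}$. So \eqref{few}
follows from \eqref{chang}.

If $\Gamma$ is torsion free and $k\ge1$, the map $x\mapsto kx$ is onto $G$, hence
preserves the Haar measure. Thus $(e_{k\gamma})_{\gamma\in\Lambda}$ also satisfies
\eqref{sg}, and \eqref{few} holds for $\sum_\gamma\rho(k\gamma|T)^2$. We multiply by
$k^{-2}$ and sum over $k$.
\end{proof}

\begin{proof}[Proof of Step \ref{st4}]
We use the Rosenblatt transformation \cite{Ro}. Fix $i$, let
$T=\{\gamma_1,\dots,\gamma_{i-1}\}$, and condition on $\psi_1,\dots,\psi_{i-1}$. The
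conditional density of $\psi_i$ is
\[
q(t)=\int w(t-\gamma_ix)\,d\mu_{T,\psi}(x).
\]
It is continuous and positive, and $|\hat q(k)|\le\rho(k\gamma_i|T)$ by \eqref{dom}.
Let $g:\bb T\to\bb R$ be the primitive of $q-1$ with mean zero, and set
$U_i=\psi_i+g(\psi_i)$. The map $t\mapsto t+g(t)$ is a homeomorphism of $\bb T$ with
derivative $q$. Hence $U_i$ is uniform given $\psi_1,\dots,\psi_{i-1}$. In particular
it is independent of $U_1,\dots,U_{i-1}$.

Since $\int g^2g'=0$, Parseval's identity gives
\[
\int g^2q\,dt=\int g^2dt=\sum_{k\ne0}\frac{|\hat q(k)|^2}{4\pi^2k^2}\le
\frac{\delta}{2\pi^2},
\]
which is the first half of \eqref{cpl}. Let $h=\max|g|$. As $g'\ge-1$ and $g$ has a
zero, we have $h\le1$. On one side of a point where the maximum is attained, we have
$|g|\ge h-s$ at distance $s\le h$. Thus $h^3/3\le\int g^2$, and $h\le\delta^{1/3}$.
\end{proof}

We record what the first three steps give together. Let $\Lambda$ be a finite Sidon
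set in a torsion free group, let $0<\delta<1$, and put
$\clo(T)=\{\gamma\in\Lambda:\Delta(\gamma|T)>\delta\}$. This set increases with $T$ by
Step \ref{st1}, and Step \ref{st2} bounds its size. By Step \ref{st3},
\begin{equation}\label{pave}
\begin{array}{l}
\Lambda\text{ has a partition into at most }CS^2\delta^{-1}\log J\text{ classes,}\\
\text{each satisfying the hypothesis of Step \ref{st4} in some order.}
\end{array}
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
The Sidon constant of a set is the supremum of those of its finite subsets. By
compactness of the space of colourings, we may therefore assume $\Lambda$ finite.
Let $\gamma_1,\dots,\gamma_m$ be one of the classes in \eqref{pave}, and let
$U=(U_i)$ be given by Step \ref{st4}. By \eqref{w} and \eqref{cpl},
\[
\bb E\|\gamma_ix-U_i\|^2\le\eta,\qquad\text{where }\eta=2\delta+C/J.
\]
Let $\nu_u$ be the conditional law of $x$ given $U=u$. For $\phi\in\bb T^m$, consider
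the probability on $G$ defined by
\[
\nu^\phi=\int_{\bb T^m}\nu_u*\nu_{\phi-u}\,du.
\]
Both $u$ and $\phi-u$ are uniform. Hence, under $\nu^\phi$, the variable
$\gamma_ix-\phi_i$ is a sum of two (dependent) variables, each distributed like
$\gamma_ix-U_i$. It follows that, for every $\phi$ and every $i$,
\[
\int\cos2\pi(\gamma_ix-\phi_i)\,d\nu^\phi\ge
1-2\pi^2\int\|\gamma_ix-\phi_i\|^2d\nu^\phi\ge1-8\pi^2\eta.
\]
Given scalars $a_i$, choose $\phi$ so that $a_i=|a_i|e^{-2\pi i\phi_i}$. Then
\[
\Big\|\sum a_ie_{\gamma_i}\Big\|_\infty\ge\re\int\sum a_ie_{\gamma_i}\,d\nu^\phi\ge
(1-8\pi^2\eta)\sum|a_i|.
\]
It remains to take $\delta=c\vp$ and $J=C/\vp$.
\end{proof}

Let $(z_\gamma)$ be independent Steinhaus variables. For a finite family
$y=(y_\gamma)$ in the trace class $S_1$, set as in \cite{P3}
\[
|||y|||_1=\inf_{y_\gamma=a_\gamma+b_\gamma}\Big\{
\Big\|\Big(\sum a_\gamma^*a_\gamma\Big)^{1/2}\Big\|_1+
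\Big\|\Big(\sum b_\gamma b_\gamma^*\Big)^{1/2}\Big\|_1\Big\}.
\]
Haagerup and Musat \cite{HM} proved that
$|||y|||_1\le\sqrt2\,\bb E\|\sum z_\gamma y_\gamma\|_1$, and that $\sqrt2$ is optimal.

\begin{cor}\label{kh}
Let $A$ be any of the pieces in Theorem \ref{main}. For every Banach space $B$, every
$1\le p\le\infty$ and every finitely supported family $(y_\gamma)_{\gamma\in A}$ in $B$,
\[
(1+\vp)^{-1}\Big\|\sum z_\gamma y_\gamma\Big\|_{L_p(B)}\le
\Big\|\sum e_\gamma y_\gamma\Big\|_{L_p(B)}\le
(1+\vp)\Big\|\sum z_\gamma y_\gamma\Big\|_{L_p(B)}.
\]
In particular, for $B=S_1$ we have
$|||y|||_1\le\sqrt2\,(1+\vp)\int\|\sum e_\gamma(x)y_\gamma\|_1dx$.
\end{cor}

\begin{proof}
The deduction is that of \cite{P1}. By the Hahn--Banach theorem, any unimodular
family $(z_\gamma)_{\gamma\in A}$ is the restriction to $A$ of the Fourier transform
of a measure of norm at most $1+\vp$. The same is true of $(\bar z_\gamma)$. By
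convolution, the $L_p(G;B)$-norms of $\sum z_\gamma e_\gamma y_\gamma$ and
$\sum e_\gamma y_\gamma$ agree within a factor $1+\vp$. Now take the $L_p$-norm in
$z$, and note that $(z_\gamma e_\gamma(x))$ is a Steinhaus family for each $x$.
\end{proof}

\begin{rem}
Torsion cannot be ignored in Theorem \ref{main}, since any infinite set of
Rademacher functions has (complex) Sidon constant $\pi/2$. The dependence on $S$ is
sharp up to a logarithm. Indeed $\{1,\dots,n\}$ has Sidon constant at most $\sqrt n$,
while \eqref{chang} applied to the Fej\'er kernel of order $2n$ shows that a subset
with Sidon constant at most $2$ has $O(\log n)$ elements.
\end{rem}

\section{Kronecker pieces}\label{s2}

A set $A\subset\Gamma$ is called \emph{$\vp$-Kronecker} if for every
$\phi\in\bb T^A$ there is $x\in G$ with $\|\gamma x-\phi_\gamma\|\le\vp$ for all
$\gamma\in A$. Thus the probability $\nu^\phi$ above has to be replaced by a single
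point.

\begin{thm}\label{kro}
Let $\Gamma$ be torsion free, let $\Lambda\subset\Gamma\setminus\{0\}$ have $n\ge16$
elements and Sidon constant at most $S$, and let $0<\vp<1/2$. Then $\Lambda$ is a
union of at most $CS^2\vp^{-3}\log(\vp^{-1}\log n)$ sets that are $\vp$-Kronecker.
\end{thm}

\begin{proof}
Apply \eqref{pave} with $\delta=(\vp/4)^3$ and $J=C\vp^{-2}\log(n/\vp)$. By
\eqref{w}, if the constant in $J$ is large enough, each noise variable satisfies
$\bb P(\|N_i\|>\vp/4)<1/(2n)$. Let $\gamma_1,\dots,\gamma_m$ be one of the classes.
By the second half of \eqref{cpl}, with probability $>1/2$ we have
$\|\gamma_ix-U_i\|\le\vp/2$ for all $i$. Since $U$ is uniform on $\bb T^m$, the
closed set
\[
D=\{u\in\bb T^m:\ \text{there is }x\in G\text{ with }
\max_i\|\gamma_ix-u_i\|\le\vp/2\}
\]
has measure $>1/2$. Therefore $D$ meets $\phi-D$ for every $\phi\in\bb T^m$. Adding
the two corresponding points of $G$, we interpolate $\phi$ within $\vp$.
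\end{proof}

It is not known whether a Sidon set can be dense in the Bohr compactification (see
\cite{GH}). The next statement is a quantitative result on this question, and on its
chromatic version (compare \cite{Ka}).

\begin{cor}
For $\Lambda$ as in Theorem \ref{kro}, there are $d\le CS^2\log\log n$ points
$x_1,\dots,x_d\in G$ such that $\max_j\|\gamma x_j\|\ge1/3$ for all
$\gamma\in\Lambda$. The Cayley graph of $\Gamma$ with generators $\pm\Lambda$ has
chromatic number at most $(\log n)^{CS^2}$.
\end{cor}

\begin{proof}
Take $\vp=1/6$, and interpolate the constant $1/2$ on each piece. Then colour
$\chi\in\Gamma$ by recording, for each $j$, which of the three intervals
$[k/3,(k+1)/3)$ contains $\chi x_j$. This uses $3^d$ colours, and two elements of the
same colour cannot differ by an element of $\Lambda$.
\end{proof}

\section{Quasi-independent pieces}\label{s3}

In this section $\Gamma$ is an arbitrary discrete Abelian group.

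\begin{thm}\label{qi}
Let $\Lambda\subset\Gamma\setminus\{0\}$ have $n\ge16$ elements and Sidon constant at
most $S$. Then $\Lambda$ is a union of at most $CS^2\log\log n$ quasi-independent
sets.
\end{thm}

As usual, relations are counted by a Riesz product. For $T$ finite, let
\[
P_T(x)=\prod_{\gamma\in T}\Big(1+\frac12\cos2\pi\gamma x\Big),\qquad\text{so that}
\qquad\int P_T\,dx=\sum_R4^{-|R|},
\]
where $R$ runs over all relations in $T$, including $0$. The point of the next lemma
is that a constant bound on $\rho$, for $J$ of order $r$, gives a bound for $P_T$
that is exponentially small in $r$. By \eqref{few}, the price is only $\log r$.

\begin{lem}\label{pow}
Let $r\ge1$ be an integer, and let $J$ be such that $\hat w(1)^r\ge1/2$. Then for all
$T$ and $\chi$,
\[
\Big|\int e_\chi P_T\,dx\Big|\le\rho(\chi|T)^r\int P_T\,dx.
\]
\end{lem}

\begin{proof}
The function $h(t)=1+(2\hat w(1)^r)^{-1}\cos2\pi t$ is non-negative. If
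$x=x_1+\dots+x_r$, then
\[
1+\frac12\cos2\pi\gamma x=\int_{\bb T^r}h(t_1+\dots+t_r)
\prod_{j=1}^rw(t_j-\gamma x_j)\,dt.
\]
Take the product over $\gamma\in T$. We obtain a function $H\ge0$ on $(\bb T^T)^r$
such that
\[
P_T(x_1+\dots+x_r)=\int H(\psi^1,\dots,\psi^r)\prod_{j=1}^rW_{T,\psi^j}(x_j)\,d\psi.
\]
Multiplying by $\prod_je_\chi(x_j)$ and integrating over $G^r$, we find
\[
\int e_\chi P_T\,dx=\int H(\psi^1,\dots,\psi^r)\prod_{j=1}^r
\Big(\int e_\chi W_{T,\psi^j}\,dx\Big)d\psi.
\]
By \eqref{dom}, the $j$th factor has modulus at most
$\rho(\chi|T)\int W_{T,\psi^j}$. The same identity with $\chi=0$ now gives the
result.
\end{proof}

\begin{lem}\label{cnt}
Let $r\ge2$. A finite set $\Lambda\subset\Gamma\setminus\{0\}$ with Sidon constant at
most $S$ has a partition into at most $CS^2\log r$ classes such that every subset
$B$ of a class satisfies
\begin{equation}\label{rel}
\sum_{R\ \mathrm{relation\ in}\ B}4^{-|R|}\le\exp(2^{-r-1}|B|).
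\end{equation}
\end{lem}

\begin{proof}
By \eqref{w}, we may choose $J=Cr$ with $\hat w(1)^r\ge1/2$. Apply Step \ref{st3} to
$\clo(T)=\{\gamma\in\Lambda:\rho(\gamma|T)>1/2\}$. By \eqref{few} we get
$CS^2\log r$ classes. Enumerate $B$ in the order of its class, and let $T$ be the set
of predecessors of $\gamma$ in $B$. By monotonicity, $\rho(\gamma|T)\le1/2$. So by
Lemma \ref{pow},
\[
\int P_{T\cup\{\gamma\}}=\int P_T+\frac12\re\int e_\gamma P_T\le
(1+2^{-r-1})\int P_T.
\]
By induction, $\int P_B\le(1+2^{-r-1})^{|B|}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{qi}]
Apply Lemma \ref{cnt} with $r=\lceil\log_2(4n)\rceil$. In each class, \eqref{rel}
gives $\sum_{R\ne0}4^{-|R|}\le e^{1/8}-1<1/4$. Colour the class at random with four
colours. The support of a non-zero relation $R$ is monochromatic with probability
$4\cdot4^{-|R|}$, so the expected number of such relations is less than $1$. Hence
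the class is a union of four quasi-independent sets.
\end{proof}

With $r$ fixed, we obtain a substitute for Theorem \ref{main} in the presence of
torsion.

\begin{cor}
There is a numerical constant $C$ such that, in any discrete Abelian group, every
set $\Lambda\not\ni0$ with Sidon constant at most $S$ is a union of at most $CS^2$
sets with Sidon constant at most $C$.
\end{cor}

\begin{proof}
By compactness, assume $\Lambda$ finite. Apply Lemma \ref{cnt} with $r=4$, and let
$B$ be a subset of a class. Select each element of $B$ independently with
probability $1/8$. Let $\ell$ be the largest length of a relation in the selected
set. By \eqref{rel},
\[
\bb E\,2^\ell\le\sum_R2^{|R|}8^{-|R|}\le e^{|B|/32},
\]
so $\bb E\ell\le|B|/16$ by Jensen's inequality. Removing the support of a longest
relation leaves a quasi-independent set, since any further relation could be added
to it. Thus $B$ has a quasi-independent subset of size at least $|B|/16$. By Pisier's
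theorem quoted in the introduction, the Sidon constant of the class is bounded by a
numerical constant.
\end{proof}

\begin{rem}
The method also gives short proofs, with explicit bounds, of two results mentioned in
the introduction.

(i) Suppose that $\gamma$ is a signed sum of at most $\ell$ distinct elements of $T$.
Let $\psi'$ be the same signed sum of the observations $\psi_\chi$. Then
$\bb E[e_\gamma(x)e^{-2\pi i\psi'}]\ge\hat w(1)^\ell$, so
$\rho(\gamma|T)\ge\hat w(1)^\ell$ by \eqref{dom}. Take $J=C\ell$, so that
$\hat w(1)^\ell>1/2$, and use the closure from the proof of Lemma \ref{cnt}. We get
$CS^2\log(2\ell)$ classes without non-zero relations of length at most $\ell$. This
is a quantitative form of Bourgain's theorem \cite{B1}.

(ii) Suppose that $\Gamma$ has exponent $m\ge2$. Let $\clo(T)$ be the intersection of
$\Lambda$ with the subgroup generated by $T$. Applying \eqref{chang} to the
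normalized indicator of the annihilator of $T$, we find
$|\clo(T)|\le2\sigma^2|T|\log m$. Step \ref{st3} and compactness then give
$CS^2\log m$ quasi-independent sets.
\end{rem}

The factor $\log\log n$ in Theorems \ref{kro} and \ref{qi} comes from a union bound
over $n$ elements, which requires $J$ to be of order $\log n$. Our estimates do not
localize this union bound. By Theorem \ref{main}, what remains of the classical
problems for $\Gamma=\bb Z$ is the following.

\begin{prb}
Is there $\vp>0$ such that every set of non-zero integers with Sidon constant at most
$1+\vp$ is a finite union of quasi-independent sets? Or of $1/6$-Kronecker sets?
\end{prb}

\section{Bounded subgaussian sequences}\label{s4}

Bounded martingale differences are subgaussian, by Azuma's inequality. Step \ref{st3}
yields a converse, up to a finite partition and a small perturbation of each term.
No group is involved, and the sequences considered need not be Sidon (see \cite{BL}).

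\begin{thm}
Let $(f_k)_{k\in V}$ be a finite family of real random variables with $|f_k|\le1$.
Assume that, for some $\sigma\ge1$ and all real $(a_k)$,
$\bb E\exp(\sum a_kf_k)\le\exp(\sigma^2\sum a_k^2/2)$. Let $0<\vp<1$. Then $V$ has a
partition into at most $C\sigma^2\vp^{-2}\log(4/\vp)$ classes with the following
property. Each class can be ordered so that there is a martingale difference sequence
$(d_k)$, indexed by the class, with $\|f_k-d_k\|_2\le\vp$ for all $k$.
\end{thm}

\begin{proof}
Let $g_k$ be $f_k$ rounded to the nearest multiple of $\vp$. Let $\cl B_T$ be the
$\sigma$-algebra generated by $(g_k)_{k\in T}$; it has at most $(4/\vp)^{|T|}$ atoms.
The proof of \eqref{chang} shows that
$\sum_k\bb E(f_k|B)^2\le2\sigma^2\log(1/\bb P(B))$ for each atom $B$ of positive
probability. Averaging over the atoms gives
\[
\sum_k\|\bb E(f_k|\cl B_T)\|_2^2\le2\sigma^2|T|\log(4/\vp).
\]
Each term on the left increases with $T$. Apply Step \ref{st3} to
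$\clo(T)=\{k:\|\bb E(f_k|\cl B_T)\|_2>\vp/2\}$. If $T$ is the set of predecessors of
$k$ in its class, put $d_k=g_k-\bb E(g_k|\cl B_T)$. Then
\[
\|f_k-d_k\|_2\le\|f_k-g_k\|_2+\|\bb E(f_k|\cl B_T)\|_2\le\vp.\qedhere
\]
\end{proof}

\section{Appendix}\label{app}

We prove Step \ref{st3}. The use of Sperner's lemma follows Aharoni and Haxell
\cite{AH}; see Aharoni and Berger \cite{AB} for colouring theorems of this type for
simplicial complexes. The triangulation is essentially the one in \cite{ACK,ST}. We
include its construction, since we need it for a closure operation rather than for a
graph.

Consider the simplex with vertex set $V$. For a point $z$ of this simplex, let
$\supp z\subset V$ be the vertex set of the smallest face containing $z$. Two
vertices of a triangulation are called neighbours if they are joined by an edge.

\begin{lem}\label{tri}
The simplex has a triangulation whose vertices can be linearly ordered so that each
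vertex $z$ has at most $2(|\supp z|-1)$ earlier neighbours.
\end{lem}

\begin{proof}
We start from the trivial triangulation, with any order on $V$, and we repeatedly
bisect edges. Each new vertex is placed last in the order. We identify a simplex with
its set of vertices. When an edge $e$ is bisected at $z'$, the new simplices are of
two kinds:
\begin{itemize}
\item the old simplices that do not contain $e$;
\item the sets $\{z'\}\cup\beta$, where $\beta\not\supset e$ and $\beta\cup e$ is an
old simplex.
\end{itemize}
In particular, a bisection never creates an edge between two existing vertices.

Each vertex $z$ will carry two sets $Y(z)\subset T(z)$ of earlier vertices, with
$|T(z)|=2|Y(z)|$, whose supports are contained in $\supp z$. Both sets are empty for
the original vertices. At a given stage, call $z$ \emph{regular} if $\tau\cup Y(z)$ is
a simplex whenever $\tau$ is a simplex containing $z$ and disjoint from $T(z)$. The
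original vertices are always regular. We need three observations about a regular
vertex $z$.

(a) We have $|Y(z)|\le|\supp z|-1$. Indeed, $\{z\}\cup Y(z)$ is a simplex lying in
the face spanned by $\supp z$.

(b) If we bisect an edge $e$ disjoint from $T(z)$, then $z$ remains regular. To see
this, let $\tau\ni z$ be a new simplex disjoint from $T(z)$. If $\tau$ is of the first
kind, then $\tau\cup Y(z)$ is an old simplex not containing $e$, so it survives. If
$\tau=\{z'\}\cup\beta$, then $\beta\cup e\cup Y(z)$ is an old simplex by regularity,
and $\beta\cup Y(z)\not\supset e$. So $\tau\cup Y(z)$ is a new simplex.

(c) Let $y\notin T(z)$ be an earlier neighbour of $z$. Bisect $\{z,y\}$ at $z'$, and
set
\[
T(z')=T(z)\cup\{z,y\},\qquad Y(z')=Y(z)\cup\{z\}.
\]
Then $z'$ is regular. Indeed, let $\{z'\}\cup\beta$ be a simplex disjoint from
$T(z')$. Then $\beta\cup\{z,y\}$ is an old simplex containing $z$ and disjoint from
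$T(z)$. Hence $\beta\cup\{z,y\}\cup Y(z)$ is an old simplex. Since
$y\notin\beta\cup Y(z')$, the set $\{z'\}\cup\beta\cup Y(z')$ is a new simplex. The
condition on supports holds because $\supp z'=\supp z\cup\supp y$.

We now define recursively how to \emph{treat} a regular vertex $z$. As long as $z$ has
an earlier neighbour $y\notin T(z)$, we bisect $\{z,y\}$ as in (c) and then treat
$z'$. Every edge bisected during the treatment of $z$ is disjoint from $T(z)$, so $z$
stays regular by (b).

The treatment terminates. This follows by descending induction on $|Y(z)|$, which is
at most $|V|-1$ by (a): each pass removes one earlier neighbour of $z$, and no new
one ever appears.

Treat the original vertices one after the other. At the end every vertex $z$ has
been treated, so all its earlier neighbours lie in $T(z)$. By (a),
$|T(z)|\le2(|\supp z|-1)$.
\end{proof}

\begin{proof}[Proof of Step \ref{st3}]
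Let $K=\lceil2L\rceil$. We go through the vertices $z$ of the triangulation of Lemma
\ref{tri} in order, and give each a label $v(z)\in\supp z$ and a colour
$c(z)\in\{1,\dots,K\}$.

Choose $c(z)$ to be a colour carried by at most $2(|\supp z|-1)/K$ earlier neighbours
of $z$. Let $T_z\subset V$ be the set of labels of the earlier neighbours of that
colour. Then
\[
|\clo(T_z)|\le L|T_z|\le|\supp z|-1,
\]
so we can choose $v(z)\in\supp z\setminus\clo(T_z)$.

Since $v(z)\in\supp z$ for every $z$, Sperner's lemma provides a simplex $\tau$ of the
triangulation on which $v$ is a bijection onto $V$. Transport the colours and the
order from $\tau$ to $V$ by this bijection. Any two vertices of $\tau$ are neighbours.
Hence, for $z\in\tau$, the set of predecessors of $v(z)$ in its colour class is
contained in $T_z$. Since $\clo$ is increasing, $v(z)$ does not belong to the closure
of this set.
\end{proof}

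\end{document}
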